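\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\ca}{\tilde{\angle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\tilde{f}}
\newcommand{\trho}{\tilde{\rho}}

\title{Smoothing of compact Alexandrov $4$-manifolds via Ricci flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  We prove that a closed topological $4$-manifold carries a metric
  with curvature bounded from below in the sense of Alexandrov if and
  only if it is smoothable. More generally, a compact $4$-dimensional
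  Alexandrov space with isolated topological singularities can be
  triangulated and is homeomorphic to a smooth orbifold. The main
  analytic tool is the canonical smoothing of Alexandrov surfaces by
  Ricci flow, applied across the singularities of codimension two.
\end{abstract}

\section*{Introduction}

Ricci flow gives a canonical way to smooth a compact Alexandrov
surface. Building on work of M.~Simon \cite{Sim}, T.~Richard \cite{Ric}
proved that such a surface is the initial condition of a unique Ricci
flow with curvature bounded from below. He deduced that
Gromov--Hausdorff convergence of the surfaces forces smooth convergence
of their flows. One would like to smooth Alexandrov spaces of higher
dimension as well. The first question is then topological: is there a
smooth manifold on which a smoothing could live?

\begin{dfn}
  An \emph{Alexandrov space} is a complete length space of finite
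  dimension with curvature bounded from below. A \emph{closed
  Alexandrov manifold} is a compact Alexandrov space which is a
  topological manifold without boundary.
\end{dfn}

In dimension at most $3$, every topological manifold is smoothable. In
each dimension $n\geq5$, some closed Alexandrov manifolds do not even
have a PL structure, see Ge and Qian \cite{GQ}. This paper settles the
remaining dimension.

\begin{thm}\label{main}
  Let $X$ be a compact Alexandrov space of dimension $4$. Assume that
  $X$ is a topological manifold without boundary outside a finite
  set. Then $X$ has a finite triangulation, and is homeomorphic to a
  smooth orbifold whose singular points are the non-manifold points of
  $X$.

  In particular, every closed Alexandrov $4$-manifold admits a smooth
  structure.
\end{thm}

\begin{rem}
  The assumption holds whenever $X$ has no boundary and its manifold
  part is orientable. Indeed, the spaces of directions of a space of
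  directions of $X$ are then orientable surfaces of positive curvature,
  hence spheres.
\end{rem}

The space $X$ is not assumed to be a limit of smooth manifolds, and no
regularity is required of its metric singularities, which may be dense.

The proof goes as follows. Let $U$ be the open set of points near which
$X$ almost splits a factor $\R^2$. At small scales, $U$ looks like
$\R^2\times N$ for a nonnegatively curved surface $N$. The surface $N$
depends on the point and on the scale, and need not be a cone. We
replace it by its Ricci flow at time $1$. Because the flow is unique,
the smoothed models nearly agree on overlaps, and they can be glued to
a smooth structure on $U$. The complement $S$ of $U$ is one-dimensional,
but may branch at all scales. We show that smoothed distance functions
have level sets which cross $S$ in finite sets and are topological
$3$-manifolds. Using them, we enclose $S$ in finitely many cones and
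thin cylinders. The cylinders turn out to be balls, and coning gives the
triangulation.

As a consequence, we can say exactly which $4$-manifolds occur in
Alexandrov geometry.

\begin{cor}\label{char}
  For a closed connected topological $4$-manifold $M$, the following
  are equivalent:
  \begin{enumerate}
  \item $M$ admits a smooth structure;
  \item $M$ is homeomorphic to a Gromov--Hausdorff limit of closed
    Riemannian manifolds of some fixed dimension with sectional
    curvature at least $-1$;
  \item $M$ is homeomorphic to an Alexandrov space.
  \end{enumerate}
\end{cor}
\begin{proof}[Proof of Corollary \ref{char}]
  A constant sequence shows that 1 implies 2. Limits as in 2 are
  Alexandrov spaces \cite{BGP}, so 2 implies 3. The Hausdorff and
  topological dimensions of an Alexandrov space agree, so Theorem
  \ref{main} shows that 3 implies 1.
\end{proof}

For instance, Freedman's manifold $E_8$ and his fake $\C P^2$
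\cite{Fre} carry no Alexandrov metric. Neither does $E_8\#E_8$, by
Donaldson's theorem \cite{Don}. The non-smoothable collapsed limits
constructed in \cite{GQ} therefore have the lowest possible dimension.

Theorem \ref{main} is an existence statement about the smooth
structure. We do not prove that the structure obtained is independent of
the choices made, nor that $X$ is a limit of smooth metrics with a
uniform lower curvature bound.

Differentiable structures on the almost regular part of an Alexandrov
space were constructed in \cite{OS} and \cite{KMS}. The work closest to
ours is that of Pro and Wilhelm \cite{PW}, who prove diffeomorphism
stability for non-collapsing sequences of \emph{smooth} $4$-manifolds.
They also argue stratum by stratum with strainers, but there the smooth
structure is given from the start. Decompositions according to the
number of almost split directions are used by Kleiner and Lott
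\cite{KL} as well. Our gluing lemma combines the method of Cheeger and
Colding \cite[Appendix 1]{CC} with Perelman's way of patching nearby
homeomorphisms \cite{Kap}. Ricci flow has been used to smooth polyhedral
$3$-manifolds in \cite{LMPS}. For recent work on flows from singular
initial data, see \cite{Flo}, \cite{FLS} and \cite{FR}.

Section \ref{planes} adapts the results of \cite{Ric} to non-compact
surfaces; we claim no novelty for it. Section \ref{atlas} builds the
smooth structure on $U$. Section \ref{slices} studies the level sets
which cross $S$, and Section \ref{end} finishes the proof. The results
we quote, together with the notation for strainers, are stated in the
appendix.

\section{Ricci flow of nonnegatively curved planes}
\label{planes}

Fix $v>0$. A \emph{$v$-plane} is a complete Alexandrov surface $(N,d)$
of nonnegative curvature, without boundary, in which every ball of any
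radius $R$ has area at least $vR^2$. Such a surface is homeomorphic to
$\R^2$. A \emph{Ricci flow of $N$} is a complete Ricci flow $g(t)$,
$t>0$, smooth for some smooth structure on the topological surface $N$,
such that for some $\kappa$:
\begin{equation}\label{bounds}
  0\leq K_{g(t)}\leq\frac{\kappa}{t},\qquad
  d-\kappa\sqrt t\leq d_{g(t)}\leq d.
\end{equation}

\begin{prop}\label{flow}
  Every $v$-plane has a unique Ricci flow. The constant $\kappa$ and a
  positive lower bound for the injectivity radius of $g(1)$ can be
  chosen to depend only on $v$.

  If pointed $v$-planes $N_j$ converge to $N$, their flows converge
  smoothly to the flow of $N$. Moreover
  $d_{g_j(t)}(y_j,z_j)\to d_{g(t)}(y,z)$ whenever $y_j\to y$ and
  $z_j\to z$.
\end{prop}

\begin{lem}\label{compact}
  Let $(N_j,d_j)$ be pointed complete surfaces of nonnegative curvature
  converging to a $v$-plane $N$. Assume that they carry complete Ricci
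  flows $g_j(t)$ on $(0,T_j)$, with $T_j\to\infty$, satisfying
  \eqref{bounds} for a fixed $\kappa$. Assume also that their balls of
  radius $R\leq\sqrt{T_j}$ have area at least $v'R^2$ for a fixed
  $v'>0$. Then a subsequence of the flows converges, as in Proposition
  \ref{flow}, to a Ricci flow of $N$ with the same $\kappa$.
\end{lem}
\begin{proof}
  The area measure of $g_j(t)$ tends to that of $d_j$ as $t\to0$
  (Theorem \ref{stab}). The total curvature is at most $4\pi$, so no set
  loses more than $8\pi t$ of area by time $t$. Hence, for some
  $\Lambda=\Lambda(v')$ and all large $j$, the $g_j(t)$-balls of radius
  $\Lambda\sqrt t$ have area at least $t$. With the curvature bound,
  this bounds the injectivity radius from below. Hamilton's compactness
  theorem \cite{Ham} gives a limit flow on a surface $N'$, with
  comparison maps $\Phi_j$ from larger and larger parts of $N'$ to $N_j$.

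  Integrating the curvature bound, we get for $0<t\leq1$:
  \[d_{g_j(1)}\leq d_j\leq t^{-\kappa}d_{g_j(1)}+\kappa\sqrt t.\]
  So the $\Phi_j$, seen as maps to $(N_j,d_j)$, subconverge to a
  homeomorphism $N'\to N$. It carries the limit flow to a flow
  satisfying \eqref{bounds}, and the distances converge.
\end{proof}

\begin{lem}\label{unique}
  A $v$-plane has at most one Ricci flow.
\end{lem}
\begin{proof}
  As in \cite{Ric}, we first identify the conformal classes. Let $g_1$
  and $g_2$ be two flows. A complete plane of nonnegative curvature is
  parabolic, so there are homeomorphisms $\varphi_i:\C\to N$ with
  $\varphi_i^*g_i(t)=e^{2u_i(\cdot,t)}|dz|^2$. As $t$ decreases to $0$,
  $u_i(\cdot,t)$ increases to a function $u_i$. By convergence of the
  areas, $\varphi_i^*\Ha^2=e^{2u_i}\,dx\,dy$. In particular
  $e^{u_i}\in L^2_{loc}$.

  Let $\psi=\varphi_2^{-1}\circ\varphi_1$. If $\gamma$ is a rectifiable
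  curve in $\C$ from $z$ to $w$, then
  \[d_{g_2(t)}(\varphi_1(z),\varphi_1(w))\leq
    d(\varphi_1(z),\varphi_1(w))\leq\int_\gamma e^{u_1}.\]
  Hence $\psi\in W^{1,2}_{loc}$, and the operator norm of its
  differential satisfies $|D\psi|\leq e^{u_1-u_2(\psi,t)}$ almost
  everywhere. Let $t\to0$. Since $\psi$ sends $e^{2u_1}dx\,dy$ to
  $e^{2u_2}dx\,dy$, we obtain for every Borel set $A$:
  \[\int_A|D\psi|^2\leq|\psi(A)|=\int_A|\det D\psi|.\]
  The equality is the area formula for planar $W^{1,2}$ homeomorphisms
  \cite[Section 3.3]{AIM}. Thus $\psi$ is $1$-quasiconformal, that is,
  holomorphic or antiholomorphic. The two flows now have the same
  conformal structure and the same initial area measure. They agree by
  Theorem \ref{surf}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
  Let $b$ be the supremum of the Busemann functions of the rays from a
  point $x\in N$. It is convex, and $b/d_x\to1$ at infinity. For large
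  $j$, the convex set $\{b\leq j\}$ thus lies between $B(x,j)$ and
  $B(x,2j)$. Its double has nonnegative curvature, diameter at most
  $8j$ and area at least $vj^2$. Approximate the doubles by smooth
  surfaces and flow these by Theorem \ref{surf}. By the Bishop--Gromov
  inequality, Lemma \ref{compact} applies. This gives existence, with
  the required bounds. Uniqueness is Lemma \ref{unique}, and continuity
  follows from the two lemmas together.
\end{proof}

We call \emph{model} a product $Z=\R^2\times N$ with a $v$-plane. We put
on it the smooth metric $g_Z=g_{\mathrm{eucl}}+g(1)$, and write $d_Z^*$
for the distance of $g_Z$. If $N$ is flat, $d_Z^*=d_Z$. Otherwise $N$
contains no line and the splitting is unique. In both cases $g_Z$ depends
only on the metric space $Z$. By a \emph{linear function} on $Z$ we mean
the first coordinate of an isometric splitting $Z=\R\times Y$. Such a
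function factors through the maximal Euclidean factor of $Z$, which the
flow does not change. We have thus proved:

\begin{cor}\label{models}
  \begin{enumerate}
  \item The metrics $g_Z$ have uniformly bounded curvature and
    injectivity radius uniformly bounded from below, and
    $d_Z^*\leq d_Z\leq d_Z^*+\kappa$.
  \item If pointed models $Z_j$ converge to $Z$, then $Z$ is a model and
    $d^*_{Z_j}$ converges to $d_Z^*$. Along a subsequence, normal
    coordinates of $g_{Z_j}$ at the base points converge to normal
    coordinates of $g_Z$.
  \item Linear functions on $Z$ are affine in normal coordinates of
    $g_Z$. Their gradients keep the same lengths and angles.
  \end{enumerate}
\end{cor}

\section{Smoothing of the strained set}
\label{atlas}

From now on $X$ is as in Theorem \ref{main}, with curvature at least
$-1$, and $F$ is the finite set of its non-manifold points. A
\emph{blow-up} of $X$ is a pointed limit of spaces $(X,d/\sigma_j,x_j)$
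with $\sigma_j\to0$. By the Bishop--Gromov inequality, there is $v>0$
with $\Ha^4(B(x,R))\geq\pi vR^4$ for all $x$ and all $R\leq1$. So every
blow-up has dimension $4$ and nonnegative curvature. By Theorem
\ref{stab}, it is a manifold outside a finite set. It follows that a
blow-up which splits $\R^2$ is a model.

The goal of this section is the following statement. We write
$d(\cdot,S)=1$ if $S$ is empty.

\begin{prop}\label{smooth}
  There are $\delta,\alpha\in(0,\frac1{100})$ and $C\geq1$ with the
  following property. Let $U$ be the set of $(2,\delta)$-strained points
  of $X$, and let $S=X\setminus U$. There exist a smooth structure on
  $U$, a Riemannian metric $h$ on $U$, a linear map $f\mapsto\tf$ from
  $C^0(U)$ to $C^\infty(U)$, and a $\frac1{100C}$-Lipschitz function
  $s\geq0$ on $X$ vanishing exactly on $S$, such that for every
  $x\in U$:
  \begin{enumerate}
  \item The unit $h$-ball at $x$ is a relatively compact subset of
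    $B(x,Cs(x))$. The value $\tf(x)$ is the integral of $f$ against a
    probability measure on $B(x,Cs(x))$ which does not depend on $f$.
  \item Let $(a,b)$ be a $(1,\alpha)$-strainer at $x$ of length at least
    $d(x,S)/2$, and let $f-d_a$ be $\alpha$-Lipschitz. Then
    $|\tf(x)-f(x)|\leq s(x)/100$ and $|d\tf_x|_h\geq s(x)/2$.
  \item If $(a',b')$ and $f'$ also satisfy the assumptions of 2, and if
    $\ca axa'\geq\pi/4$ and $\ca bxa'\geq\pi/4$, then $d\tf_x$ and
    $d\tf'_x$ are linearly independent.
  \end{enumerate}
\end{prop}

We begin with a gluing lemma which involves no curvature. Here $\B(R)$
is the open ball of radius $R$ about $0$ in $\R^4$.

\begin{lem}\label{glue}
  The following holds if $\eps>0$ is small enough. Let $U$ be a
  separable metrizable space. Assume that each $x\in U$ has an open
  neighbourhood $U_x$ with a homeomorphism $\phi_x:U_x\to\B(100)$
  sending $x$ to $0$, and that
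  \begin{equation}\label{overlap}
    \big||\phi_x(z)-\phi_x(w)|-|\phi_y(z)-\phi_y(w)|\big|\leq\eps
    \qquad\text{for }z,w\in U_x\cap U_y.
  \end{equation}
  Then $U$ has a smooth structure, a Riemannian metric $h$ and a linear
  map $f\mapsto\tf$ from $C^0(U)$ to $C^\infty(U)$ such that for every
  $y\in U$:
  \begin{enumerate}
  \item The unit $h$-ball at $y$ is relatively compact in $U_y$, and
    $\tf(y)$ is the integral of $f$ against a probability measure on
    $U_y$ which does not depend on $f$.
  \item There is a linear isometry $L_y:T_yU\to\R^4$ with the following
    property. If $|f-\ell\circ\phi_y|\leq\eps$ on $U_y$ for an affine
    function $\ell$ with $|d\ell|=1$, then
    $|\tf(y)-f(y)|\leq\frac1{100}$ and
    $|d\tf_y-d\ell\circ L_y|\leq\frac1{100}$.
  \end{enumerate}
\end{lem}
\begin{proof}
  We write $\Psi$ for any number which tends to $0$ with $\eps$,
  uniformly in all other data. Let $U_x(R)=\phi_x^{-1}(\B(R))$.

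  \emph{Overlaps.} Suppose that $U_x(20)$ meets $U_y(20)$. By
  \eqref{overlap}, $U_x(20)\cap U_y$ lies in a compact subset of $U_y$.
  It is therefore open and closed in the connected set $U_x(20)$, so
  $U_x(20)\subset U_y$. A map of a ball with small distortion is close
  to an isometry. Hence there is a Euclidean isometry $A_{yx}$ with
  $|\phi_y-A_{yx}\phi_x|\leq\Psi$ on $U_x(20)$. If $U_x(10)$ meets
  $U_{x'}(10)$ and both meet $U_y(20)$, then $A_{yx'}A_{x'x}$ is
  $\Psi$-close to $A_{yx}$. Indeed, both approximate $\phi_y\phi_x^{-1}$
  on a ball of radius $9$.

  Choose a maximal set $I\subset U$ such that the $U_x(1)$, $x\in I$,
  are disjoint. The $U_x(3)$, $x\in I$, cover $U$. For any $y$, the
  points $x\in I$ with $U_x(20)\cap U_y(20)\neq\emptyset$ have
  $\frac12$-separated images under $\phi_y$. So there are at most $m$ of
  them, for a universal $m$. We can then split $I$ into classes
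  $I_1,\dots,I_m$ in each of which the sets $U_x(20)$ are disjoint.

  \emph{The atlas.} Let $\tau=5/m$ and $R_k=10-k\tau$. By induction on
  $k$, we construct open embeddings $\psi_x:U_x(10)\to\R^4$ for
  $x\in I_1\cup\dots\cup I_k$ such that:
  \begin{itemize}
  \item $|\psi_x-\phi_x|\leq\Psi$;
  \item on $\psi_x(U_x(R_k)\cap U_{x'}(R_k))$, the map
    $\psi_{x'}\psi_x^{-1}$ is smooth, with differential $\Psi$-close to
    that of $A_{x'x}$.
  \end{itemize}
  By degree theory, the first condition implies that $\psi_x(U_x(R))$
  contains $\B(R-\Psi)$ for $1\leq R\leq10$.

  For $k=1$ take $\psi_x=\phi_x$. Assume step $k$ is done and let
  $y\in I_{k+1}$. Below, $x$ runs through the points of
  $I_1\cup\dots\cup I_k$ such that $U_x(10)$ meets $U_y(10)$. Fix a smooth
  cutoff $\chi\geq0$, depending only on $k$, equal to $1$ on
  $\B(R_k-\tau/4)$ and supported in $\B(R_k-\tau/8)$. On the set
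  $O=U_y(10)\cap\bigcup_xU_x(R_k-\tau/3)$, define
  \[G=\frac{\sum_x(\chi\circ\psi_x)\,A_{yx}\psi_x}{\sum_x\chi\circ\psi_x}.\]
  Then $|G-\phi_y|\leq\Psi$. The maps being averaged are $\Psi$-close to
  each other in $C^1$, so $G\psi_x^{-1}$ is smooth, with differential
  $\Psi$-close to that of $A_{yx}$.

  The map $G$ is injective on
  $O'=U_y(10-\tau/2)\cap\bigcup_xU_x(R_k-\tau/2)$. Indeed, two points of
  $O'$ with the same image are $\Psi$-close in the charts. So they lie
  in a coordinate ball of some $\psi_x$ contained in $O$, and $G$ is
  injective on such a ball. Thus $G\phi_y^{-1}$ is an open embedding of
  $\phi_y(O')$ which is $\Psi$-close to the inclusion.

  Fix a grid in $\R^4$ whose cubes have diameter $\tau/20$. Let $Q$ be
  the union of the closed cubes which meet
  $\phi_y\big(U_y(R_{k+1})\cap\bigcup_xU_x(R_{k+1})\big)$. The
  $\tau/10$-neighbourhood of $Q$ lies in $\phi_y(O')$, and there are only
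  finitely many possibilities for $Q$. So Theorem \ref{EK} gives a
  homeomorphism $H$ of $\R^4$, $\Psi$-close to the identity, which equals
  $G\phi_y^{-1}$ on $Q$. We set $\psi_y=H\circ\phi_y$, which completes
  step $k+1$. After $m$ steps, the restrictions of the $\psi_x$ to the
  $U_x(5)$ form a smooth atlas.

  \emph{The metric and the operator.} Now let $\chi\geq0$ be a fixed
  cutoff equal to $1$ on $\B(7/2)$ and supported in $\B(4)$. Normalize
  the functions $\chi\circ\psi_x$, $x\in I$, to a partition of unity
  $(\zeta_x)$. Its gradients are universally bounded in the charts. With
  a fixed radial mollifier $\mu$ supported in $\B(1/2)$, set
  \[h=\sum_x\zeta_x\,\psi_x^*g_{\mathrm{eucl}},\qquad
    \tf=\sum_x\zeta_x\,\big((f\circ\psi_x^{-1})*\mu\big)\circ\psi_x.\]
  On $U_x(5)$, $h$ is $\Psi$-close to $\psi_x^*g_{\mathrm{eucl}}$. Also
  $U_x(5)\subset U_y$ whenever $\zeta_x(y)\neq0$. This gives 1.

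  For these $x$, the differentials of the maps $A_{yx}\psi_x$ at $y$ are
  all $\Psi$-close to one linear isometry $L_y$. If $f$ is as in 2, then
  $f\circ\psi_x^{-1}$ is $\Psi$-close to the affine function
  $\ell\circ A_{yx}$. Its mollification is therefore $\Psi$-close to
  $\ell\circ A_{yx}$ in $C^1$. This gives 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
  Fix $\eps$ as in Lemma \ref{glue}. By Corollary \ref{models}, we can
  fix $r\in(0,\frac1{100})$ such that, in every model, normal
  coordinates of $g_Z$ are defined on balls of radius $100r$ and change
  distances there by at most $\eps r/3$. Set $C=(\kappa+2)/r$.

  Let $\alpha<\frac1{100C}$ be small. There is $\delta\leq\alpha$ with the
  following property. Suppose that $\sigma\leq\delta$ and that $x$ has a
  $(2,\delta)$-strainer of length at least $\sigma/\delta$. Then there
  are a model $Z$ and an open embedding
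  $\theta:B(x,\sigma/\alpha)\to Z$ which changes the distance $d/\sigma$
  by at most $\alpha$, and whose image contains
  $B(\theta(x),\frac1{2\alpha})$. Otherwise a sequence of
  counterexamples with $\delta\to0$ would converge to a blow-up which
  splits $\R^2$, and Theorem \ref{stab} would give a contradiction.

  This choice of $\delta$ defines $U$ and $S$. For $y\in U$, let $l(y)$
  be the supremum of the lengths of the $(2,\delta)$-strainers at $y$.
  It is locally bounded away from $0$. Let
  $s_0=\frac12r\delta\min(1,l)$ on $U$ and $s_0=0$ on $S$, and set
  \[s(x)=\inf_{y\in X}\big(s_0(y)+\alpha\,d(x,y)\big).\]
  This function is $\alpha$-Lipschitz and vanishes exactly on $S$. For
  $x\in U$, choose $Z_x$ and $\theta_x$ as above for the scale
  $\sigma(x)=s(x)/r$. Let $U_x$ be the preimage under $\theta_x$ of the
  $g_{Z_x}$-ball of radius $100r$ about $\theta_x(x)$, and let
  \[\phi_x=r^{-1}\exp_{\theta_x(x)}^{-1}\circ\,\theta_x:U_x\to\B(100).\]
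  By Corollary \ref{models}, $U_x\subset B(x,Cs(x))\subset U$.

  We claim that two things hold if $\alpha$ is small enough:
  \begin{enumerate}[(i)]
  \item The charts $\phi_x$ satisfy \eqref{overlap}.
  \item For $f$ as in item 2, $|f/s(x)-\ell\circ\phi_x|\leq\eps$ on $U_x$
    for an affine function $\ell$ with $|d\ell|=1$. For a pair $f,f'$ as
    in item 3, $\ell$ and $\ell'$ can be chosen so that their gradients
    make an angle between $\pi/4$ and $3\pi/4$.
  \end{enumerate}
  Suppose that one of them fails at points $x_j$ for a sequence
  $\alpha_j\to0$. A subsequence of $(X,d/\sigma(x_j),x_j)$ converges to
  a blow-up $Z$. Through the maps $\theta_{x_j}$, it is also the limit
  of the models $Z_{x_j}$.

  If $U_{y_j}$ meets $U_{x_j}$, then $\sigma(y_j)/\sigma(x_j)\to1$. So
  $Z$ is also the limit of the $Z_{y_j}$, through the maps
  $\theta_{y_j}$. Let $z_j,w_j\in U_{x_j}\cap U_{y_j}$ converge to
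  $z,w\in Z$. By Corollary \ref{models},
  \[d^*_{Z_{x_j}}(\theta_{x_j}z_j,\theta_{x_j}w_j)\quad\text{and}\quad
    d^*_{Z_{y_j}}(\theta_{y_j}z_j,\theta_{y_j}w_j)\]
  both converge to $d_Z^*(z,w)$. By the choice of $r$, (i) holds for
  large $j$.

  The strainers in (ii) have length at least
  $s(x_j)/(2\alpha_j)$, which is much larger than $\sigma(x_j)$. By
  Theorem \ref{strain}, the functions $(f_j-f_j(x_j))/\sigma(x_j)$
  converge to a linear function on $Z$. For a pair, the two limits make
  an angle between $\pi/4$ and $3\pi/4$. Items 2 and 3 of Corollary
  \ref{models} then give (ii) for large $j$. This proves the claim.

  The proposition now follows from Lemma \ref{glue}.
\end{proof}

\section{Level sets through the singular set}
\label{slices}

We fix the objects given by Proposition \ref{smooth}. The set $S$ is
compact and contains $F$. If it is empty there is nothing more to
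prove, so we assume that it is not. For a $2$-Lipschitz function $f$ on
$X$, we have on $U$:
\begin{equation}\label{close}
  |\tf-f|\leq2Cs\leq\tfrac1{50}\,d(\cdot,S).
\end{equation}
We set $\tf=f$ on $S$, which makes $\tf$ continuous on $X$.

\begin{lem}\label{two}
  For every $\vartheta>0$ there is $\beta(\vartheta)>0$ with the
  following property. If $(a,b)$ and $(a',b')$ are
  $(1,\beta(\vartheta))$-strainers at $x$ with $\ca axa'\geq\vartheta$
  and $\ca bxa'\geq\vartheta$, then $x\in U$.
\end{lem}
\begin{proof}
  Take counterexamples $x_j$ with $\beta\to0$, and blow up at scales
  much smaller than the lengths of the strainers. The limit contains two
  distinct lines through the base point, so it splits $\R^2$. Then $x_j$
  is $(2,\delta)$-strained for large $j$, a contradiction.
\end{proof}

Let $\eta\leq\min(\alpha,\beta(\pi/4))$. We say that $f:X\to\R$ is
\emph{straight at $p$} if there is a $(1,\eta)$-strainer $(q,b)$ at $p$
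such that $f-d_q$ is $\eta$-Lipschitz on $X$. This is an open condition
on $p$. If $p\in S$, item 2 of Proposition \ref{smooth} applies to $f$ at
all points of $U$ near $p$. In particular $\tf$ is a submersion there.

\begin{prop}\label{bundle}
  The following holds if $\eta$ is small enough. Let $f$ be straight at
  $p\in S$, and set $c=f(p)$ and $\rho=d_p$. Then for some $\sigma_0>0$
  the set
  \[\Omega=\{0<\trho<\sigma_0,\ |\tf-c|<\trho/3\}\]
  is contained in $U$, and $(\tf-c,\trho)$ makes it a trivial smooth
  $S^2$-bundle over the triangle $\{0<y<\sigma_0,\ |t|<y/3\}$.
\end{prop}
\begin{proof}
  Let $x\in\Omega$. By \eqref{close}, $|f(x)-c|\leq\rho(x)/2$. The
  functions $f-d_q$ and $d_q+d_b$ are $\eta$-Lipschitz near $p$. So
  $d_q$ and $d_b$ both change by at most $(\frac12+2\eta)\rho(x)$
  between $p$ and $x$. If $\sigma_0$ is small, this gives
  $\ca qxp\geq\pi/4$ and $\ca bxp\geq\pi/4$. By Theorem \ref{strain},
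  $x$ also has a $(1,\eta)$-strainer $(p,x')$ of length at least
  $\rho(x)/2$. Lemma \ref{two} shows that $x\in U$, and Proposition
  \ref{smooth} shows that $d\tf_x$ and $d\trho_x$ are independent.

  Thus $(\tf-c,\trho)$ is a proper submersion from $\Omega$ to the
  triangle. It is a trivial bundle whose fibre $L$ is a closed surface,
  a priori possibly empty or disconnected.

  Suppose that $L$ is not a sphere for a sequence $\eta_j\to0$ and some
  $p_j$, $f_j$. Choose $\sigma_j$ much smaller than the corresponding
  $\sigma_0$ and than the length of the strainer, and so small that
  $(X,d/\sigma_j,p_j)$ is $1/j$-close to the tangent cone at $p_j$. A
  subsequence converges to a cone which splits a line, that is, to
  $\R\times\mathrm{Cone}(\Sigma)$ with $\Sigma$ a compact surface. This
  blow-up is a manifold outside a finite set, so at some point of the
  axis. The local homology at such a point shows that $\Sigma=S^2$.

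  The maps $(f_j-c_j,\rho_j)/\sigma_j$ converge to the map
  $(t,w)\mapsto(t,|(t,w)|)$, which is a trivial $\Sigma$-bundle over
  $\{|t|<y\}$. Consider the open squares centred at $(0,1)$ with
  half-sides $0.05$, $0.1$, $0.15$ and $0.2$. Let $A_1$ and $A_3$ be the
  preimages of the first and third under the limit map, transported to
  $X$ by Theorem \ref{stab}. Let $A_2$ and $A_4$ be the preimages of the
  second and fourth under $(\tf_j-c_j,\trho_j)/\sigma_j$. By
  \eqref{close}, for large $j$,
  \[A_1\subset A_2\subset A_3\subset A_4.\]
  The inclusions $A_1\subset A_3$ and $A_2\subset A_4$ are homotopy
  equivalences, hence so is $A_2\subset A_3$. Therefore $L$ is homotopy
  equivalent to $S^2$, a contradiction.
\end{proof}

We now fix $\eta$. By Proposition \ref{bundle}, the level set
$\{\tf=c\}$ near $p$ is a cone over $S^2$ which meets $S$ only at its
vertex $p$. The same applies at the points of $S$ near $p$. So, in a
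small closed neighbourhood of $p$, \emph{every level set of $\tf$ meets
$S$ in a finite set and is a topological $3$-manifold, smooth outside
this finite set}.

\begin{prop}\label{cyl}
  In the setting of Proposition \ref{bundle}, assume that $p\notin F$.
  For all small $\sigma$ and all $t<t'$ in
  $(c-\sigma/4,c+\sigma/4)$, the set
  \[P=\{\trho\leq\sigma,\ t\leq\tf\leq t'\}\]
  is a closed topological $4$-ball. Its boundary is the union of the
  two $3$-balls $P\cap\{\tf=t\}$ and $P\cap\{\tf=t'\}$ and of
  $P\cap\{\trho=\sigma\}\cong S^2\times[t,t']$.
\end{prop}

We call $P$ a \emph{cylinder for $f$ over $[t,t']$}, of radius $\sigma$.
The two $3$-balls are its \emph{ends}, and $P\cap\{\trho=\sigma\}$ is its
\emph{side}. The side is a smooth hypersurface of $U$, transverse to the
level sets of $\tf$. The set $P\cap\{\trho<\sigma\}$ is the \emph{core}
of $P$.

\begin{proof}
  Let $D=\{\trho\leq\sigma,\ \tf=t\}$ and
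  $D'=\{\trho\leq10\sigma,\ \tf=t\}$. Then $D$ is a compact $3$-manifold
  with boundary $S^2$, and $D'$ is $D$ with a collar attached. We show
  that the inclusion of $D$ in $D'$ is null-homotopic, using two
  retractions.

  Near $p$, $f$ increases at rate at least $\frac12$ along the gradient
  curves of $d_q$, and decreases at rate at least $\frac12$ along those
  of $d_b$ (Theorem \ref{strain}). Follow the first curves where $f<t$,
  and the second where $f>t$, until $f=t$. This defines a continuous map
  $\Pi$ from $B(p,2\sigma)$ to $\{f=t\}$. The path from $x$ to $\Pi(x)$
  depends continuously on $x$ and has length at most $2|f(x)-t|$.

  Let $\mathcal T=\{|\tf-t|\leq s/10\}\cap B(p,7\sigma)$. From a point
  $x\in\mathcal T\cap U$, follow the $h$-gradient line of $\tf$ to the
  level $t$. On $B(x,Cs(x))$ we have $|d\tf|_h\geq s/2\geq s(x)/4$. So
  this level is reached within the unit $h$-ball at $x$, and $x$ moves by
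  at most $Cs(x)$. Setting $\Pi'(x)=x$ on $\mathcal T\cap S$, we get a
  continuous map $\Pi':\mathcal T\to D'$ which is the identity on $D$.

  Since $|\tf-f|\leq s/100$ near $p$, the image of $\Pi$ lies in
  $\mathcal T$. If $x\in D$, then $|f(x)-t|\leq s(x)/100$. The path from
  $x$ to $\Pi(x)$ thus has length at most $s(x)/50$, and along it
  $|f-t|\leq s(x)/100$ and $s\geq s(x)/2$. So this path stays in
  $\mathcal T$. Composing these paths with $\Pi'$, we see that the
  inclusion of $D$ in $D'$ is homotopic to $\Pi'\circ\Pi|_D$. The latter
  factors through $B(p,2\sigma)$, which is contractible by Theorem
  \ref{stab}.

  Hence $D$ is contractible, and is a $3$-ball by the Poincar\'e
  conjecture. The same holds for the other end. The union $\partial P$ of
  the ends and the side is therefore a $3$-sphere. For small $\sigma$,
  $P$ lies in a topological chart $\R^4$ about $p$. Outside the finite
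  set $S\cap\partial P$, the sphere is piecewise smooth in $U$, hence
  locally flat. By Theorem \ref{KB}, it bounds a closed $4$-ball in the
  chart. The set $P\setminus\partial P$ is bounded, non-empty, and open
  and closed in $\R^4\setminus\partial P$. So it is the interior of that
  ball.
\end{proof}

\section{End of the proof}
\label{end}

We first cover a part of $S$ on which a single function is straight.

\begin{lem}\label{slabs}
  Let $K\subset S\setminus F$ be compact, and let $f$ be straight at
  every point of $K$. Let $J$ be a compact interval and $\lambda>0$. For
  every fine enough subdivision $t_0<\dots<t_n$ of $J$, and every $i$,
  there are finitely many disjoint cylinders for $f$ over
  $[t_{i-1},t_i]$, of diameter less than $\lambda$, whose cores cover
  $K\cap\{t_{i-1}\leq f\leq t_i\}$.
\end{lem}
\begin{proof}
  For $c\in J$, the set $K\cap\{f=c\}$ is finite. Choose $\sigma$ such
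  that Proposition \ref{cyl} applies at each of its points $p$, and such
  that the sets $\{\tilde d_p\leq\sigma\}$ are disjoint and have
  diameter less than $\lambda$. By compactness there is
  $\tau(c)\in(0,\sigma/4)$ such that the open sets
  $\{\tilde d_p<\sigma\}$ cover $K\cap\{|f-c|\leq\tau(c)\}$. In a fine
  enough subdivision, each interval lies in some
  $(c-\tau(c),c+\tau(c))$.
\end{proof}

Near any point $q\in S$, the distance from $q$ is straight except at $q$
itself. The next lemma takes care of the centre.

\begin{lem}\label{cone}
  Let $q\in S$, and let $f$ be a function with $f=d_q$ near $q$ and
  $f-d_q$ $\eta$-Lipschitz. For small $c>0$, the neighbourhood
  $H=\{\tf\leq c\}$ of $q$ is homeomorphic to the cone over
  $\partial H=\{\tf=c\}$, by a homeomorphism which is the identity on
  $\partial H$.
\end{lem}
\begin{proof}
  By \eqref{close}, $H$ shrinks to $q$ as $c\to0$. For small $c$, Theorem
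  \ref{strain} shows that $f$ is straight on $H\setminus\{q\}$, and that
  item 2 of Proposition \ref{smooth} applies on $H\cap U$. We may also
  assume that $H\setminus\{q\}$ misses $F$.

  Let $0<c'<c$, and apply Lemma \ref{slabs} to $J=[c',c]$ and
  $K=S\cap f^{-1}(J)$. Remove the cores of the cylinders from a slab
  $\{t_{i-1}\leq\tf\leq t_i\}$. What remains is a compact smooth manifold
  with corners in $U$. The function $\tf$ is a submersion on it and on
  the sides of the cylinders, so it is the product of its bottom with
  $[t_{i-1},t_i]$. By Proposition \ref{cyl}, this product structure
  extends over each cylinder: cone it first over the top end, and then
  over the $4$-ball. So each slab is a product, with its top and bottom
  as the two ends.

  Letting $c'\to0$, we find that $H\setminus\{q\}$ is homeomorphic to
  $\partial H\times(0,1]$. The lemma follows by one-point
  compactification.
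\end{proof}

To pass from one centre to another, we use that two strainers at a point
of $S$ are almost parallel.

\begin{lem}\label{parallel}
  There is $\eta_0\in(0,\eta/100)$ with the following property. If
  $(a,b)$ and $(a',b')$ are $(1,\eta_0)$-strainers at $x\in S$, then one
  of the functions $d_a-d_{a'}$ and $d_a+d_{a'}$ is $\eta/3$-Lipschitz
  near $x$.
\end{lem}
\begin{proof}
  Let $\vartheta=\eta/20$ and $\eta_0<\min(\eta/100,\beta(\vartheta))$.
  Choose shortest paths from $x$ to the four points. Moving the points
  towards $x$ along these paths preserves the strainers, and makes the
  comparison angles tend to the true angles. So, by Lemma \ref{two}, one
  of the true angles $\angle axa'$ and $\angle bxa'$ is at most
  $\vartheta$.

  Suppose it is the first. Then every shortest path from $x$ to $a'$
  makes an angle greater than $\pi-\vartheta-3\eta_0$ with the chosen
  path to $b$. Let $b''$ be a point of the latter close to $x$. By the
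  first variation formula, $(a',b'')$ is a
  $(1,\vartheta+4\eta_0)$-strainer at $x$. Also $(a,b'')$ is a
  $(1,\eta_0)$-strainer. By Theorem \ref{strain}, the function
  \[d_a-d_{a'}=(d_a+d_{b''})-(d_{a'}+d_{b''})\]
  is $\eta/10$-Lipschitz near $x$. In the second case the same holds for
  $d_b-d_{a'}$, and we conclude since $d_a+d_b$ is $\eta_0$-Lipschitz
  near $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  \emph{Step 1: cutting $S$ into pieces.} By Theorem \ref{strain}, we
  can cover $S$ by open balls $B_j=B(q_j,R_j)$, $1\leq j\leq m$, with
  distinct centres in $S$, such that every point of
  $B(q_j,2R_j)\setminus\{q_j\}$ lies outside $F$ and has a
  $(1,\eta_0)$-strainer of the form $(q_j,x')$. Each sphere
  $\{d_{q_j}=R\}$ with $0<R<2R_j$ meets $S$ in a finite set. So we can
  decrease the radii slightly, one after another, until the finite sets
  $S\cap\{d_{q_j}=R_j\}$ are disjoint and contain no centre. Let
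  \[K_j=\big(S\cap\{d_{q_j}\leq R_j\}\big)\setminus
    (B_1\cup\dots\cup B_{j-1}).\]
  These compact sets cover $S$. We call a point $x\in K_i\cap K_j$, with
  $i<j$, a \emph{junction}. It lies on the sphere $\{d_{q_i}=R_i\}$ and
  on no other of the spheres. Thus there are finitely many junctions,
  none is a centre, and each belongs to exactly two pieces. Near $x$,
  \begin{equation}\label{sides}
    K_i=S\cap\{d_{q_i}\leq R_i\},\qquad K_j=S\cap\{d_{q_i}\geq R_i\}.
  \end{equation}

  \emph{Step 2: matching the functions.} At such a junction, Lemma
  \ref{parallel} gives a sign for which
  \[e_x=\pm(d_{q_i}-R_i)-(d_{q_j}-d_{q_j}(x))\]
  is $\eta/3$-Lipschitz on a ball $B(x,3\sigma)$. It vanishes at $x$.
  Take $\sigma$ so small that these balls are disjoint and contain no
  centre. Let $\chi_x$ be a $1/\sigma$-Lipschitz function with values in
  $[0,1]$, equal to $1$ on $B(x,\sigma)$ and to $0$ outside
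  $B(x,2\sigma)$. Then $\chi_xe_x$ is $\eta$-Lipschitz. Set
  \[f_j=d_{q_j}+\sum_x\chi_xe_x,\]
  where $x$ runs through the junctions of $K_j$ with earlier pieces. The
  function $f_j-d_{q_j}$ is $\eta$-Lipschitz, so $f_j$ is straight on
  $K_j\setminus\{q_j\}$.

  Near a junction $x\in K_i\cap K_j$ with $i<j$, we have $f_i=d_{q_i}$
  and $f_j=\pm f_i+\mathrm{const}$. By item 1 of Proposition
  \ref{smooth}, $\tf_j=\pm\tf_i+\mathrm{const}$ near $x$ as well. Choose
  disjoint open neighbourhoods $O_x$ of the junctions in which these
  identities and \eqref{sides} hold, and in which the \emph{wall}
  $\{\tf_i=R_i\}$ meets $S$ only at $x$.

  \emph{Step 3: enclosing $S$.} If $q_j\in K_j$, choose a neighbourhood
  $H_j=\{\tf_j\leq c_j\}$ as in Lemma \ref{cone}. We take these so small
  that they are disjoint and that $H_j$ misses the other pieces. In this
  case let $K_j'=K_j\cap\{f_j\geq c_j\}$, and let $J_j$ be a compact
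  interval starting at $c_j$ and extending beyond $f_j(K_j)$. If
  $q_j\notin K_j$, let $K_j'=K_j$, and let $J_j$ contain $f_j(K_j)$ in its
  interior.

  Choose $\lambda>0$ so small that, for $i\neq j$:
  \begin{itemize}
  \item a set of diameter less than $\lambda$ which meets $K_i'$ misses
    $H_j$;
  \item two intersecting sets of diameter less than $\lambda$, one
    meeting $K_i'$ and the other $K_j'$, are both contained in $O_x$ for
    some junction $x\in K_i\cap K_j$.
  \end{itemize}
  Apply Lemma \ref{slabs} to $K_j'$, $f_j$ and $J_j$, with a subdivision
  containing the values of $f_j$ at the junctions of $K_j$. Discard the
  cylinders which miss $K_j'$. If $x$ is a junction of $K_j$, a cylinder
  for $f_j$ contained in $O_x$ lies on one side of the wall. Discard it
  too if this is not the side of $K_j$ given by \eqref{sides}. Such a
  cylinder meets $K_j$ only at $x$.

  We call the remaining cylinders and the sets $H_j$ \emph{holes}. They
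  have the following properties.
  \begin{enumerate}[(a)]
  \item Each hole is a cone over its boundary, by Proposition \ref{cyl}
    and Lemma \ref{cone}.
  \item The holes have disjoint interiors. Two of them can only meet in
    a common level set, and they lie on opposite sides of it.
  \item Only finitely many points of $S$ lie outside the interiors of
    the holes. Each such point $p$ lies on a level set of some $\tf_j$
    and on no side of a cylinder. Near $p$, each of the two open sides of
    this level set is contained in the interior of a hole.
  \end{enumerate}
  At a junction, the two holes in (c) are cylinders from the two
  families. At any other point they are cylinders over consecutive
  intervals, or a cylinder and $H_j$.

  By (b), the sides of two cylinders can only meet along their boundary
  spheres, inside a common level set. By Sard's theorem we can change
  the radii one after another, by amounts too small to affect (a), (b)
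  and (c), so that these spheres meet transversally in the level set.

  \emph{Step 4: the triangulation.} Let $Y$ be the complement in $X$ of
  the interiors of the holes. By (c), $Y\cap S$ is finite, and $Y$ is a
  level set near each $p\in Y\cap S$. By Proposition \ref{bundle}, $p$
  has a small closed neighbourhood $\Delta_p$ in $Y$ which is a cone over
  a smooth $2$-sphere. Removing the interiors of the $\Delta_p$ leaves a
  compact set $Y_0\subset U$.

  In suitable smooth coordinates about any of its points, $Y_0$ is a
  union of coordinate orthants and faces of these. In the same
  coordinates, this also holds for the spheres $\partial\Delta_p$ and for
  the intersections of $Y_0$ with the boundaries of the holes. So $Y_0$ is
  a Whitney stratified set in which all these subsets are unions of
  strata. By Theorem \ref{low}, it has a finite triangulation in which
  they are subcomplexes. Coning over the spheres $\partial\Delta_p$
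  triangulates $Y$, and the boundaries of the holes become subcomplexes.
  By (a), coning over these triangulates $X$.

  \emph{Step 5: the smooth structure.} The points of $F$ are vertices.
  Since $X$ is a manifold at all other points, the link of each vertex is
  a $3$-dimensional polyhedral homology manifold, hence a closed
  $3$-manifold. By Theorem \ref{stab}, it is homotopy equivalent to the
  space of directions at the vertex. So it is connected and has finite
  fundamental group, and it is simply connected if the vertex is not in
  $F$. By Theorem \ref{low}, it is a spherical space form $S^3/\Gamma$,
  with $\Gamma$ trivial outside $F$.

  Removing open regular neighbourhoods of the points of $F$ thus leaves
  a compact PL $4$-manifold, which is smoothable. Its boundary components
  are diffeomorphic to the manifolds $S^3/\Gamma$. Gluing back the
  quotients by $\Gamma$ of the closed unit ball, we obtain a smooth
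  orbifold homeomorphic to $X$.
\end{proof}

\appendix

\section{Facts from Alexandrov geometry and topology}

We write $d_a$ for the distance from $a$, and $\ca axb$ for the
comparison angle at $x$. A \emph{$(k,\eta)$-strainer} at $x$ consists of
$k$ pairs $(a_i,b_i)$ such that $\ca a_ixb_i>\pi-\eta$, and such that the
comparison angle at $x$ between two points from different pairs exceeds
$\pi/2-\eta$. Its \emph{length} is the smallest distance from $x$ to one
of its points. A strainer at $x$ is also a strainer at all nearby points.

The next facts are standard consequences of angle comparison, the
splitting theorem and the existence of tangent cones, see \cite{BGP}. For
gradient curves, see \cite{Pet}.

\begin{thm}\label{strain}
  Let $X$ be an Alexandrov space of curvature at least $-1$.
  \begin{enumerate}
  \item If $(a,b)$ is a $(1,\eta)$-strainer at $x$, then $d_a+d_b$ is
    $\eta$-Lipschitz near $x$, and any two shortest paths from $x$ to $a$
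    make an angle at most $2\eta$. Near $x$, the gradient curves of $d_a$
    depend continuously on their starting point and have speed at most
    $1$, and $d_a$ increases along them at rate at least $\cos^2\eta$.
  \item Let $(a_j,b_j)$ be $(1,\eta_j)$-strainers at $x_j$ of length
    $l_j$. Suppose that $\eta_j$, $\sigma_j$ and $\sigma_j/l_j$ tend to
    $0$, and that $(X,d/\sigma_j,x_j)$ converges to $Z$. Along a
    subsequence, shortest paths from $x_j$ to $a_j$ and $b_j$ converge to
    the two halves of a line, and $(d_{a_j}-d_{a_j}(x_j))/\sigma_j$
    converges to the coordinate of the corresponding splitting of $Z$.
    For several strainers, the angle between two limit rays is at least
    the lower limit of the corresponding comparison angles.
  \item For every $q\in X$ and $\eta>0$, each $x\neq q$ close enough to
    $q$ has a $(1,\eta)$-strainer $(q,x')$ of length at least
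    $d(q,x)/2$.
  \end{enumerate}
\end{thm}

The first two items below are due to Perelman, see \cite{Per} and
\cite{Kap}. The third is from \cite[\S10]{BGP}.

\begin{thm}\label{stab}
  \begin{enumerate}
  \item Small open balls about a point of an Alexandrov space are
    homeomorphic to the open cone over its space of directions. In
    dimension at least $3$, the space of directions is connected and has
    finite fundamental group.
  \item Let pointed $n$-dimensional Alexandrov spaces $(X_j,x_j)$ with a
    common lower curvature bound converge to an $n$-dimensional space
    $(Z,z)$, and let $R>0$. For large $j$ there are open embeddings of
    $B(z,R+1)$ in $X_j$, with images containing $B(x_j,R)$, whose
    distance to the given Gromov--Hausdorff approximations tends to $0$.
  \item In the same situation, the Hausdorff measures $\Ha^n$ converge
    weakly.
  \end{enumerate}
\end{thm}

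We need three results on surfaces. The first goes back to Alexandrov and
the second to Simon \cite{Sim}; both are recalled in \cite{Ric}. The third
is due to Topping and Yin \cite{TY}.

\begin{thm}\label{surf}
  \begin{enumerate}
  \item An Alexandrov $2$-sphere of nonnegative curvature is a
    Gromov--Hausdorff limit of smooth $2$-spheres of nonnegative
    curvature.
  \item For every $V>0$ there are $\kappa>0$ and $T\in(0,1)$ with the
    following property. If a smooth closed surface has $K\geq0$, diameter
    at most $D$ and area at least $VD^2$, then its Ricci flow exists on
    $[0,TD^2)$ and satisfies \eqref{bounds}.
  \item Two complete conformal Ricci flows on $\C$, defined for $t>0$,
    agree if their area measures converge weakly as $t\to0$ to the same
    non-atomic Radon measure.
  \end{enumerate}
\end{thm}

We now turn to topology. The next statement follows from the deformation
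theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}.

\begin{thm}\label{EK}
  Let $Q\subset O\subset\R^n$, with $Q$ compact and $O$ open. For every
  $\eps>0$ there is $\eps'>0$ such that every open embedding
  $O\to\R^n$ which is $\eps'$-close to the inclusion agrees on $Q$ with a
  homeomorphism of $\R^n$ which is $\eps$-close to the identity.
\end{thm}

In dimension at least $4$, a submanifold of codimension one has no
isolated point at which local flatness fails, by Kirby \cite{Kir}. With
Brown's collaring and Schoenflies theorems \cite{Br1}, \cite{Br2}, this
gives:

\begin{thm}\label{KB}
  A topological $3$-sphere in $\R^4$ which is locally flat outside a
  finite set bounds a closed topological $4$-ball.
\end{thm}

Finally, we use the following, for which see \cite{Gor}, \cite{MT} and
\cite{HM} respectively.

\begin{thm}\label{low}
  \begin{enumerate}
  \item A compact Whitney stratified set has a finite triangulation in
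    which the closures of the strata are subcomplexes.
  \item (Perelman) A closed connected $3$-manifold with finite
    fundamental group is diffeomorphic to a spherical space form.
  \item Every compact PL $4$-manifold, with or without boundary, admits
    a smooth structure.
  \end{enumerate}
\end{thm}

\end{document}
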